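\documentclass[11pt]{amsart}

\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\title[Exact cobordisms from tight to overtwisted manifolds]{Lagrangian concordance and exact cobordisms from tight to overtwisted contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\maxtb}{\overline{\tb}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Int}{\operatorname{int}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

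\begin{document}

\begin{abstract}
We show that exact symplectic cobordisms do not preserve tightness of contact $3$-manifolds. In fact every closed contact $3$-manifold, overtwisted or not, is related to a tight one by exact symplectic homology cobordisms in both directions. The cobordisms are built from a Legendrian knot which is Lagrangian concordant to and from the standard unknot but which, unlike the unknot, has contact width $-1$. Cables of this knot give Lagrangian concordances from knots of maximal Thurston--Bennequin number to unknots with arbitrarily many stabilizations.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}
\label{sec:intro}

Cobordisms in contact topology are directed, and the standard obstructions to their existence come from maps that run from the invariants of the positive end to those of the negative end. If the positive end is an overtwisted contact manifold or a stabilized Legendrian knot, then its contact homology vanishes, and so must that of the negative end. It is natural to ask whether this algebraic fact has a geometric cause: must the negative end itself be overtwisted, or stabilized?

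In this paper we show that the answer is no in both cases. All contact structures are positive and cooriented, and all Legendrian knots are oriented. Unless otherwise stated, knots lie in the standard contact $S^3$; for our purposes this is the same as working in $\R^3$.

\begin{definition}
Let $(Y_\pm,\xi_\pm)$ be closed contact $3$-manifolds. An \emph{exact cobordism} (or Liouville cobordism) from $Y_-$ to $Y_+$ is a compact symplectic manifold $(W,d\lambda)$ with oriented boundary $Y_+\sqcup -Y_-$ such that $\lambda$ restricts to a contact form for $\xi_\pm$ on $Y_\pm$. It is a \emph{homology cobordism} if both inclusions $Y_\pm\to W$ induce isomorphisms on integral homology.

For Legendrian knots $\Lambda_\pm$, we write $\Lambda_-\prec\Lambda_+$ if there is a \emph{Lagrangian concordance} from $\Lambda_-$ to $\Lambda_+$. This is a properly embedded Lagrangian cylinder in the symplectization $\R_t\times S^3$ which agrees with $\R\times\Lambda_\pm$ for $\pm t\gg 0$.
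\end{definition}

Etnyre and Honda \cite{eh-cobordisms} proved that an overtwisted $3$-manifold admits a Stein cobordism to every connected contact $3$-manifold. In the other direction, Wand \cite{wand} proved that Legendrian surgery preserves tightness. Together with Colin's theorem on connected sums \cite{colin-sum}, this says that a Stein or Weinstein cobordism with tight negative end has tight positive end. The corresponding statement for non-exact symplectic cobordisms is false, by work of Gay \cite{gay} and Wendl \cite{wendl}. Between these lies the exact case, which is the natural setting of Symplectic Field Theory; see \cite{latschev-wendl,wendl} for discussion. Our main result settles it.

\begin{theorem}[see Theorem~\ref{thm:main}]
\label{thm:main-intro}
For every closed connected contact $3$-manifold $Z$, there is a tight contact $3$-manifold $Y$ with exact homology cobordisms from $Y$ to $Z$ and from $Z$ to $Y$.
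\end{theorem}

\begin{corollary}[see Corollary~\ref{cor:minimal}]
There is a tight contact structure on an irreducible integral homology sphere which admits an exact cobordism to every closed connected contact $3$-manifold, including the overtwisted ones.
\end{corollary}

\noindent
In particular, no invariant whose vanishing passes from the positive to the negative end of an exact cobordism can characterize overtwistedness. For contact homology this was shown by Avdek \cite{avdek}, through a direct computation. The corollary gives a single example that works for all such invariants at once.

The cobordisms in Theorem~\ref{thm:main-intro} come from Lagrangian concordances to the standard $\tb=-1$ unknot $U$. These were studied by Cornwell, Ng, and Sivek \cite{cns}, who found strong restrictions on knots with $U\prec\Lambda\prec U$ and proved that a concordance from a nontrivial knot to $U$ is never decomposable; further restrictions appear in \cite{chantraine-legout,wu}. More recently Dimitroglou Rizell \cite{dr} discovered that concordances become flexible once both ends are stabilized many times. With Golovko \cite{drg1}, he used this to find concordances from stabilized nontrivial knots to stabilized unknots. By taking Whitehead doubles, they then showed that $\prec$ is not antisymmetric even on fillable knots \cite{drg2}.

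We also take satellites of such concordances, using a pattern that turns the stabilized unknot back into $U$. Our main task is to show that the resulting knots are geometrically much more rigid than $U$. Recall from \cite{eh-cabling} that the \emph{contact width} $w(K)$ of a knot type $K$ is the supremum of the dividing slopes of solid tori with convex boundary that represent $K$. The unknot has width $0$.

\begin{theorem}[see Theorem~\ref{thm:knot}]
\label{thm:knot-intro}
There is a Legendrian knot $\Lambda$ with $U\prec\Lambda\prec U$ whose smooth knot type has contact width $-1$.
\end{theorem}

\noindent
The exterior of $U$ is a standard neighborhood of a Legendrian knot, so copies of it can be found in every contact $3$-manifold. Replacing them by the exterior of $\Lambda$ changes the manifold only by exact homology cobordisms. However, the boundary of the new piece is incompressible and cannot be pushed inward so as to change its dividing slope. We will see that two such replacements can remove every overtwisted disk.

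Theorem~\ref{thm:knot-intro} also answers our opening question for knots.

\begin{theorem}[see Theorem~\ref{thm:cables}]
For each $n\geq 2$ there is a Legendrian knot which has maximal Thurston--Bennequin number in its smooth knot type, and which is Lagrangian concordant to and from a $(2n-2)$-fold stabilization of $U$.
\end{theorem}

In Section~\ref{sec:satellites} we construct a first knot $\Lambda_0$ with $U\prec\Lambda_0\prec U$. In Section~\ref{sec:width} we show that its width is negative, using the theorem of Dynnikov and Prasolov \cite{dp} on arc index, and we deduce that a suitable cable of it has width $-1$. Section~\ref{sec:cobordisms} proves Theorem~\ref{thm:main-intro}, and ends with some questions that our methods leave open.

%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Satellites That Are Concordant to the Unknot}
\label{sec:satellites}

\subsection{Review of satellites and of concordances between stabilized knots}

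Given a Legendrian knot $\Lambda$ and a Legendrian pattern $P\subset J^1(S^1)$, we write $S(\Lambda,P)$ for the image of $P$ under the identification of $J^1(S^1)$ with a standard neighborhood of $\Lambda$. We will use the following two results.

\begin{proposition}[{\cite[Theorem~2.4]{cns}}]
\label{prop:satellite}
If $\Lambda_-\prec\Lambda_+$, then $S(\Lambda_-,P)\prec S(\Lambda_+,P)$ for every Legendrian knot $P\subset J^1(S^1)$.
\end{proposition}

\begin{theorem}[{\cite[Theorem~1.1]{dr}}]
\label{thm:dr}
Suppose that there is a smooth concordance from a Legendrian knot $\Lambda_-$ to a Legendrian knot $\Lambda_+$ which is cylindrical at its ends and totally real in $\R\times S^3\cong\C^2\ssm\{0\}$. Then for some $k$, the knots $\Lambda_\pm'$ obtained from $\Lambda_\pm$ by $k$ positive and $k$ negative stabilizations satisfy $\Lambda_-'\prec\Lambda_+'$.
\end{theorem}

The next corollary is proved in \cite{drg1} for knots that bound decomposable Lagrangian disks. We need it for a knot that does not, so we include the argument.

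\begin{corollary}
\label{cor:slice}
If $R$ is a smoothly slice knot type, then there are a Legendrian representative $R'$ of $R$ and a Legendrian unknot $U'$ such that $\tb(R')=\tb(U')$ and $U'\prec R'\prec U'$.
\end{corollary}

\begin{proof}
Since $\tb+r$ is always odd, we can stabilize a representative of $R$ and an unknot until they have the same $\tb$ and the same rotation number $r$. Let $C$ be a generic smooth concordance between them, in either direction, with cylindrical ends. The ends are totally real, and $C$ has finitely many complex points. Let $d_+$ and $d_-$ be the algebraic counts of positive and negative complex points.

By Lai's formulas (see \cite{forstneric}), $d_++d_-$ is the sum of the tangent and normal Euler numbers of $C$, taken relative to $\partial_t$ and to the Reeb field $i\partial_t$ at the ends. Likewise $d_+-d_-$ is the first Chern number of $T\C^2|_C$ relative to the trivialization given at the ends by $\partial_t$ and the tangent vectors to the knots. Up to sign, these two numbers are the differences of $\tb$ and of $r$ at the two ends. Hence $d_+=d_-=0$, and the complex points can be cancelled in pairs by a compactly supported isotopy \cite{forstneric}.

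Theorem~\ref{thm:dr} now applies in both directions. Stabilization is a satellite operation, so by Proposition~\ref{prop:satellite} we may use the same $k$ for both.
\end{proof}

\subsection{A standard unknot inside a stabilized one}

We next find a pattern which is geometrically essential but which takes $U'$ to $U$.

\begin{lemma}
\label{lem:pattern}
Let $V$ be a standard neighborhood of a Legendrian unknot $U'$, and let $\eta$ be the core of the complementary solid torus. There is a Legendrian knot $P\subset\Int V$ such that
\begin{enumerate}
\item $P$ is Legendrian isotopic to $U$ in $S^3$;
\item $\lk(P,\eta)=0$;
\item the link $P\cup\eta$ is not split.
\end{enumerate}
\end{lemma}

\begin{proof}
In a Darboux ball in $V$, draw two standard unknots $O_1$ and $O_2$ side by side, with both fronts oriented clockwise. Let $\beta_0$ be the straight arc from $O_2$ to $O_1$ that joins their facing cusps. The link $O_1\cup O_2\cup\eta$ is trivial. Its group, based at the midpoint of $\beta_0$, is freely generated by the oriented meridians $x$ and $y$ of $O_1$ and $O_2$ at the ends of $\beta_0$, together with a meridian $e$ of $\eta$. Put
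\[
g=xy^{-1},\qquad v=ege^{-1}g^{-1}.
\]

Choose a ball $D^2\times I$ that meets each of $\beta_0$, $O_1$, $O_2$, $\eta$ in a single vertical strand, so that the loops around the last three strands represent $x,y,e$. Let $\beta$ be obtained from $\beta_0$ by replacing its strand with the graph of a loop that represents $v$ in the thrice-punctured disk. The word $v$ becomes trivial when $e=1$, so $\beta$ is isotopic to $\beta_0$ once we forget $\eta$.

Push $\beta$ away from $\eta$ into $\Int V$, and approximate it by a Legendrian arc, keeping its ends fixed. Let $P$ be the Legendrian band sum of $O_1$ and $O_2$ along $\beta$: we remove the two cusps and join the loose ends by two Reeb push-offs of $\beta$. This is the inverse of a pinch move \cite{ehk}. It respects the orientations of $O_1$ and $O_2$, and $\tb(P)=-1-1+1=-1$.

In $S^3$ the band can be isotoped to cross a splitting sphere for $O_1\cup O_2$ exactly once. Thus $P$ is a connected sum of two unknots, however the band is twisted, and (1) follows from the classification of Legendrian unknots \cite{ef}. Since $P$ is homologous to $O_1+O_2$ in $V$, we also have (2).

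If $P\cup\eta$ were split then it would be the unlink, whose group has two generators. On the other hand, $P\cup\eta$ bounds a pair of ribbon disks built from three minima and our one band. As for any ribbon disks (cf.\ \cite{gordon}), the link group surjects onto the group of their exterior, which is
\[
G=\langle x,y,e\mid y=vxv^{-1}\rangle.
\]
For any $(c_x,c_y,c_e)\in\Q^3$, let $x,y,e$ act on $\Q$ by $z\mapsto 2z+c_x$, $z\mapsto 2z+c_y$, and $z\mapsto 2z+c_e$ respectively. Then $g$ is translation by $\delta=c_x-c_y$, and $v$ is translation by $2\delta-\delta=\delta$. Therefore
\[
vxv^{-1}(z)=2(z-\delta)+c_x+\delta=2z+c_y,
\]
and we have an action of $G$. These actions all have the same linear part, so their translation parts form a $3$-dimensional space of $1$-cocycles on $G$ with values in a $1$-dimensional module. A cocycle is determined by its values on a generating set, so $G$ cannot be generated by two elements. This proves (3).
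\end{proof}

For the rest of the paper, $R$ is the square knot, the connected sum of the two trefoils. It is slice, and we fix $R'$ and $U'$ as in Corollary~\ref{cor:slice} and $P$ and $\eta$ as in Lemma~\ref{lem:pattern}. Viewing $P$ as a pattern, we have $S(U',P)=U$. Proposition~\ref{prop:satellite} then shows that $\Lambda_0=S(R',P)$ satisfies
\begin{equation}
\label{eq:lambda0}
U\prec\Lambda_0\prec U.
\end{equation}
In particular $\tb(\Lambda_0)=-1$ by \cite{chantraine}, and the smooth knot type $K_0$ of $\Lambda_0$ is slice. Since $\tb(R')=\tb(U')$, the identification between neighborhoods of $U'$ and $R'$ preserves Seifert framings. Thus $K_0$ is the untwisted satellite of $R$ with pattern $P\subset V$.

%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Bounds on Contact Width}
\label{sec:width}

In this section we prove Theorem~\ref{thm:knot-intro}. We assume familiarity with convex surfaces, as developed in \cite{giroux,honda}.

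\subsection{Review of convex solid tori}

A \emph{convex solid torus} is a solid torus with a tight contact structure and convex boundary. Its \emph{slope} is the slope of its dividing curves, where $a\mu+b\lambda$ has slope $a/b$. Here $\mu$ is the meridian and $\lambda$ is a longitude, which in $S^3$ is always the Seifert longitude. By tightness the slope is finite.

We say that $N'$ is a \emph{thickening} of $N$ if $N\subset\Int N'$ and $N'\ssm\Int N\cong T^2\times I$. A convex solid torus is \emph{standard} if it has two dividing curves and integer slope. A contact $T^2\times I$ with convex boundary is an \emph{invariant layer} if it is contactomorphic, relative to either boundary component, to a collar inside a vertically invariant neighborhood of that component. The following facts can be found in \cite{honda}; see also \cite{eh-cabling}.

\begin{enumerate}
\item[(C1)] Slopes do not decrease under thickening. Conversely, if $N$ has slope $s$, then for each rational $s'\leq s$ it is a thickening of a convex solid torus with two dividing curves of slope $s'$.

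\item[(C2)] A standard solid torus is a standard neighborhood of a Legendrian knot, whose contact framing is given by the slope. It can be embedded as an arbitrarily thin standard neighborhood of any other Legendrian knot.

\item[(C3)] If $N'$ is a thickening of $N$ and both are standard of the same slope, then $N'\ssm\Int N$ is an invariant layer. Stacking two invariant layers gives an invariant layer. Attaching an invariant layer to the exterior of a standard solid torus in $S^3$ gives the exterior of a thinner standard solid torus of the same slope.

\item[(C4)] Let $N\subset S^3$ be a convex solid torus and let $f$ differ from its slope. After a small thickening, $\partial N$ is ruled by Legendrian curves of slope $f$. Let $2n_f(N)$ be the number of times such a curve meets the dividing set, so that its twisting relative to $\partial N$ is $-n_f(N)$. Suppose that $n_f(N)\geq2$, and that a convex annulus outside $N$ has a ruling curve as a boundary component and a dividing arc with both ends on that curve. Then there is a bypass along the annulus, and attaching it gives a convex thickening $N'$ with $n_f(N')<n_f(N)$.
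\end{enumerate}

If $K$ is slice, then $\maxtb(K)\leq-1$ by the slice-Bennequin inequality \cite{rudolph}. By (C1) and (C2), every convex solid torus representing $K$ then has negative slope. For the unknot these slopes accumulate at $0$. They can also be very close to $0$ for nontrivial ribbon knots, as one sees from Yasui's examples \cite{yasui}.

\subsection{The width of $K_0$ is negative}

The following lemma is our reason for choosing the square knot as the companion.

\begin{lemma}
\label{lem:square}
Every solid torus $N\subset S^3$ representing $R$ has a standard thickening.
\end{lemma}

\begin{proof}
We may assume that $N$ is convex. Since the left-handed trefoil is a summand of $R$, there is a solid torus $V_0$ representing this trefoil such that $N\subset\Int V_0$ and some meridian disk of $V_0$ meets $N$ in a single meridian disk. Negative torus knots are uniformly thick \cite[Theorem~1.2]{eh-cabling}, which means in particular that every solid torus representing one has a standard thickening. So we may assume that $V_0$ is standard.

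A meridional ruling curve of $\partial V_0$ has twisting $-1$, and it cobounds a convex annulus in $V_0\ssm\Int N$ with a meridional ruling curve of $\partial N$. If $n_\infty(N)\geq2$, then some dividing arc of this annulus has both ends on $\partial N$. By (C4) we can thicken $N$ inside $V_0$ so as to decrease $n_\infty(N)$. This number never vanishes, so we eventually reach $n_\infty(N)=1$, and then $N$ is standard.
\end{proof}

Both components of the link $P\cup\eta$ are unknotted. For $m\geq0$, let $\eta_m$ be the knot obtained from $\eta$ by $m$ right-handed full twists along a disk bounded by $P$. In other words, we regard the exterior of $P$ as an unknotted solid torus containing $\eta$, and we apply the diffeomorphism of this solid torus that adds $m$ to every slope.

\begin{lemma}
\label{lem:twists}
There is an $m\geq0$ such that $\maxtb(\eta_m)<-1$.
\end{lemma}

\begin{proof}
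We first bound $\maxtb$ of the mirrors $\overline{\eta_m}$ from below. Place the mirror of the pair (exterior of $P$, $\eta$) so that the solid torus is a standard neighborhood of $U$, and approximate the knot inside it by a Legendrian knot $\zeta$. Now embed this solid torus as a standard neighborhood of a Legendrian unknot with $\tb=-1-m$. This subtracts $m$ from every slope, so the image of $\zeta$ has knot type $\overline{\eta_m}$. Since $\lk(P,\eta)=0$, the knot $\zeta$ has a Seifert surface inside the solid torus, and so its Thurston--Bennequin number does not change. Hence $\maxtb(\overline{\eta_m})\geq\tb(\zeta)$ for all $m\geq0$.

Dynnikov and Prasolov \cite{dp} proved that the arc index of any knot $J$ is equal to $-\maxtb(J)-\maxtb(\overline{J})$. If the lemma were false, then every $\eta_m$ would have arc index at most $1-\tb(\zeta)$. The $\eta_m$ would then represent only finitely many knot types.

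By Lemma~\ref{lem:pattern}, the wrapping number of $\eta$ in the exterior of $P$ is even and nonzero. Kouno, Motegi, and Shibuya \cite[Theorem~3.2]{kms} proved that in a twist family with wrapping number at least $2$, each knot type occurs only finitely often. This is a contradiction.
\end{proof}

\begin{proposition}
\label{prop:negative}
We have $w(K_0)<0$.
\end{proposition}

\begin{proof}
Let $m$ be as in Lemma~\ref{lem:twists}, and suppose that $w(K_0)>-1/(m+1)$. By (C1), $K_0$ is represented by a convex solid torus $N$ with two dividing curves of slope $-1/(m+1)$. This lies inside a solid torus $V_1$ representing $R$, as a neighborhood of the pattern $P$. By Lemma~\ref{lem:square} we may assume that $V_1$ is standard. Its slope is at most $-1$ because $R$ is slice.

Choose a Legendrian unknot whose $\tb$ equals this slope, and let $\psi\colon V_1\to S^3$ be a contact embedding onto a standard neighborhood of it. Then $\psi$ preserves the Seifert framings of $V_1$ and of $N$. Let $c$ be a meridional ruling curve of $\partial\psi(V_1)$, so that $\tb(c)=-1$. Since $K_0$ is an untwisted satellite, the core of $\psi(N)$ and the curve $c$ form a link of type $P\cup\eta$.

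In particular $\psi(N)$ is unknotted. Its exterior $Q$ is a solid torus that contains $c$, and the roles of meridian and longitude are exchanged for $Q$. Thus $Q$ is standard of slope $-(m+1)$. Embed $Q$ as a standard neighborhood of $U$. This adds $m$ to every slope, so it takes $c$ to a Legendrian knot of type $\eta_m$. Since $c$ is nullhomologous in $Q$, this knot still has $\tb=-1$, contrary to the choice of $m$.
\end{proof}

\subsection{Cables}

To apply gluing arguments later, we need slightly more than a computation of the width. The following is a weakening of the uniform thickness property of \cite{eh-cabling}.

\begin{definition}
A knot type $K$ is \emph{weakly uniformly thick} if every convex solid torus that represents $K$ and has slope at least $\maxtb(K)$ admits a standard thickening of slope $\maxtb(K)$.
\end{definition}

\noindent
By (C1), such a knot type satisfies $w(K)=\maxtb(K)$.

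For coprime $p\geq2$ and $q$, let $C_{p,q}\subset J^1(S^1)$ be a ruling curve on the boundary of a standard neighborhood of the zero section, chosen to have slope $q/p$ when the companion has $\tb=-1$. For such a companion, the satellite with pattern $C_{p,q}$ is a $(p,q)$-cable. The cabling torus gives it the framing $pq$, so its Thurston--Bennequin number is
\begin{equation}
\label{eq:tb-cable}
pq-|p+q|.
\end{equation}

\begin{theorem}
\label{thm:knot}
Let $p\geq2$ be large enough that $w(K_0)\leq-2/p$, and let $\Lambda=S(\Lambda_0,C_{p,1})$. Then $U\prec\Lambda\prec U$, and the knot type $K$ of $\Lambda$ is weakly uniformly thick, with $w(K)=\maxtb(K)=\tb(\Lambda)=-1$.
\end{theorem}

\begin{proof}
By \eqref{eq:tb-cable}, $S(U,C_{p,1})$ is an unknot with $\tb=-1$, so it is $U$ \cite{ef}. Hence $U\prec\Lambda\prec U$ by \eqref{eq:lambda0} and Proposition~\ref{prop:satellite}. It follows that $K$ is slice and that $\maxtb(K)=\tb(\Lambda)=-1$.

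For the rest we use the cabling annulus, following the method of \cite{eh-cabling}. Let $N$ be a convex solid torus representing $K$ with slope at least $-1$. Its slope is negative, so its dividing set, with all components oriented in parallel, has class
\[
[\Gamma_N]=2(a\mu_K-b\lambda_K),\qquad 0<a\leq b.
\]
Here $a$ and $b$ need not be coprime. We must show that $N$ has a convex thickening with $a=b=1$.

The core of $N$ lies on a torus that bounds a solid torus representing $K_0$. Let $A$ be the part of this torus outside $N$. It is an annulus whose boundary consists of two curves of slope $p$ on $\partial N$. We take these to be ruling curves and make $A$ convex. Each of them meets the dividing sets of $\partial N$ and of $A$ in $2n$ points, where
\[
n=n_p(N)=a+pb\geq2.
\]
If some dividing arc of $A$ has both ends on the same boundary component, then we thicken $N$ using (C4). The slope stays in $[-1,0)$ and $n$ decreases. After finitely many steps we may therefore assume that the dividing set of $A$ consists of $2n$ arcs running from one boundary component to the other.

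Attach an invariant neighborhood of $A$ to $N$ and round the four edges. The result is a copy of $T^2\times I$ whose boundary components $T_0$ and $T_1$ are convex, and each of them bounds a solid torus representing $K_0$. Let $\mu$ and $\lambda$ be the meridian and longitude of $K_0$. The core of $N$ and the core of $A$ both represent
\[
F=\mu+p\lambda\in H_1(T^2\times I).
\]

Each $T_i$ is the union of a copy of $A$ and one of the two annuli of $\partial N\ssm\partial A$. Its dividing set $\Gamma_i$ crosses both of these annuli in $2n$ arcs. Orient $\Gamma_0$ and $\Gamma_1$ so that they always cross $A$ in the same direction. Both have negative slope, so for a suitable choice of this direction we have
\[
[\Gamma_i]=2(a_i\mu-b_i\lambda),\qquad a_i,b_i>0,\qquad pa_i+b_i=n.
\]

Now consider the difference $\Gamma_0-\Gamma_1$. The arcs on the two copies of $A$ cancel. The arcs on $\partial N$ fit together to form $\pm\Gamma_N$, whose class in $T^2\times I$ is $\pm2bF$. What remains comes from edge rounding \cite[Lemma~3.11]{honda}. At each of the four edges, each of the $2n$ arcs is shifted along the edge by $1/(4n)$ of a full turn, so the total contribution is $\varepsilon F$ with $|\varepsilon|\leq2$. After exchanging $T_0$ and $T_1$ if necessary, we conclude that
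\[
[\Gamma_0]-[\Gamma_1]=2jF\qquad\text{for some } j\geq b-1.
\]
Comparing coefficients of $\lambda$ gives
\[
b_1=b_0+pj>p(b-1),\qquad\text{and so}\qquad pa_1=a+pb-b_1<b+p.
\]
If $b\geq2$, then
\[
\frac{a_1}{b_1}<\frac{b+p}{p^2(b-1)}\leq\frac{2+p}{p^2}\leq\frac2p.
\]
Thus $T_1$ has slope greater than $-2/p\geq w(K_0)$, which is impossible. Hence $a=b=1$.
\end{proof}

From now on we fix $\Lambda$ and $K$ as in Theorem~\ref{thm:knot}. Such a knot exists by Proposition~\ref{prop:negative}, and it is nontrivial because the unknot has width $0$.

\begin{theorem}
\label{thm:cables}
For $n\geq2$, the knot $\Lambda_n=S(\Lambda,C_{n,-1})$ has maximal Thurston--Bennequin number in its smooth knot type. It satisfies $U_n\prec\Lambda_n\prec U_n$, where $U_n$ is a $(2n-2)$-fold stabilization of $U$.
\end{theorem}

\begin{proof}
Let $U_n=S(U,C_{n,-1})$. Both $U_n$ and $\Lambda_n$ have $\tb=1-2n$ by \eqref{eq:tb-cable}. Since $U_n$ is an unknot, it is a $(2n-2)$-fold stabilization of $U$ \cite{ef}. The concordances are given by Proposition~\ref{prop:satellite}.

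If $\tb(\Lambda_n)$ were not maximal, then the $(n,-1)$-cable of $K$ would have a representative with $\tb=2-2n$. Its twisting relative to the cabling torus would be $2-n\leq0$, so we could make this torus convex while keeping the knot on it. Since $w(K)=-1$, the torus has slope $-a/b$ with $a\geq b>0$. Any Legendrian curve of slope $-1/n$ on it has twisting at most $-(an-b)\leq1-n$, a contradiction.
\end{proof}

\begin{remark}
The knot $\Lambda_2$ has the same smooth type and the same $\tb$ as the satellite $S(\Lambda,\Delta_2)$ of \cite{cns}. The main obstruction to $\Lambda\prec U$ in that paper rests on the fact that $S(U,\Delta_2)$ is a stabilization, which forces $S(\Lambda,\Delta_2)$ to have no augmentations. Theorem~\ref{thm:cables} shows that $S(\Lambda,\Delta_2)$ need not be a stabilization itself.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Tight Manifolds and Exact Cobordisms}
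\label{sec:cobordisms}

\subsection{Gluing knot exteriors}

Our proof of tightness uses Colin's isotopy discretization \cite{colin-sum,colin-gluing}, in the manner of Honda's state traversal \cite{honda-gluing}. Call a contact manifold a \emph{maximal exterior} if it is contactomorphic to $S^3\ssm\Int N$, where $N$ is a standard solid torus of slope $\maxtb(J)$ representing a weakly uniformly thick knot type $J$.

\begin{proposition}
\label{prop:gluing}
Let $Y=M_1\cup E\cup M_2$ be a closed contact manifold made of two maximal exteriors $M_1$, $M_2$ and an invariant layer $E$ between them. Then $Y$ is tight.
\end{proposition}

\begin{proof}
Say that a convex torus $T\subset Y$ is \emph{good} if there is some decomposition $Y=M_1\cup E\cup M_2$ as in the statement for which $T$ lies in $\Int E$ and is parallel to $\partial E$. By (C3), both $M_1\cup E$ and $E\cup M_2$ embed in the standard $S^3$. So the complement of a good torus is tight.

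We claim that if $T$ is good and $T'$ is a disjoint convex torus that cobounds a product region with $T$, then $T'$ is good. By symmetry, suppose that this region lies on the side of $T$ that contains $M_1$. Identify $M_1\cup E$ with $S^3\ssm\Int N$, where $N$ is standard of slope $\maxtb(J)$ and $J$ is weakly uniformly thick. Under this identification $\partial M_2=\partial N$, and $T'$ bounds a thickening of $N$. This thickening has slope at least $\maxtb(J)$ by (C1), so it has in turn a standard thickening $N'$ of slope $\maxtb(J)$. Then $M_1'=S^3\ssm\Int N'$ is a maximal exterior, and $E'=N'\ssm\Int N$ is an invariant layer by (C3). The decomposition $Y=M_1'\cup E'\cup M_2$ shows that $T'$ is good.

Now suppose that $Y$ contains an overtwisted disk $D$. Start with a good torus in the given layer $E$. Since $D$ lies in a ball, there is a smooth isotopy which moves this torus off $D$. Divide the isotopy into time intervals so short that, during each one, the torus stays inside a fixed tubular neighborhood as a graph. A boundary component of that neighborhood is then disjoint from, and parallel to, the tori at both ends of the interval. After small perturbations we obtain a finite sequence of convex tori in which consecutive terms are disjoint and cobound a product. The first term is good and the last is disjoint from $D$. By the claim the last term is also good, which is a contradiction.
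\end{proof}

\subsection{Cobordisms from concordances}

Fix a contact form $\alpha$ for the standard $S^3$, and let $\alpha_0=dz-y\,dx$ on $J^1(S^1)$. Given Legendrian knots $\Lambda_\pm$, choose embeddings $\iota_\pm$ of a neighborhood of the zero section into $S^3$ which carry the zero section to $\Lambda_\pm$ as an oriented knot and satisfy $\iota_\pm^*\alpha=\alpha_0$. For a small standard neighborhood $N$ of the zero section, set
\[
M(\Lambda_\pm)=S^3\ssm\iota_\pm(\Int N).
\]
The map $\iota_+\circ\iota_-^{-1}$ identifies collars of the boundaries of these two exteriors. So if a contact manifold contains a copy of $M(\Lambda_+)$, we can replace it by $M(\Lambda_-)$.

\begin{proposition}
\label{prop:replace}
Suppose that $\Lambda_-\prec\Lambda_+$. Then the following holds for all sufficiently small $N$. If a closed contact manifold $Z_-$ is obtained from $Z_+$ by replacing finitely many disjoint copies of $M(\Lambda_+)$ with $M(\Lambda_-)$, then there is an exact homology cobordism from $Z_-$ to $Z_+$.
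\end{proposition}

\begin{proof}
Let $L$ be the concordance. By the relative Weinstein neighborhood theorem, there are a compact tubular neighborhood $N'$ of the zero section and a symplectic embedding
\[
\Phi\colon(\R\times N',d(e^t\alpha_0))\to(\R\times S^3,d(e^t\alpha))
\]
which takes the cylinder over the zero section to $L$ and equals $\mathrm{id}\times\iota_\pm$ for $\pm t\gg0$. Take any $N\subset\Int N'$.

The $1$-form $\Phi^*(e^t\alpha)-e^t\alpha_0$ is closed and vanishes for $|t|\gg0$. It is therefore equal to $dh_0$ for a function $h_0$ which is zero for $t\ll0$ and equal to a constant $c$ for $t\gg0$. Extend $h_0\circ\Phi^{-1}$ to a function $h$ on $\R\times S^3$ which is zero for $t\ll0$ and equal to $c$ for $t\gg0$. Then $\lambda=e^t\alpha-dh$ is a primitive of the symplectic form which agrees with $e^t\alpha$ for $|t|\gg0$ and satisfies $\Phi^*\lambda=e^t\alpha_0$.

Let $X=(\R\times S^3)\ssm\Phi(\R\times\Int N)$. Through $\Phi$ and $\iota_+$, a collar of the boundary of $(X,\lambda)$ is identified with a collar of the boundary of $(\R\times M(\Lambda_+),e^t\alpha)$. Choose a contact form $\alpha_+$ on $Z_+$ which restricts to $\alpha$ on each of the given copies of $M(\Lambda_+)$. In $(\R\times Z_+,e^t\alpha_+)$, replace each copy of $\R\times M(\Lambda_+)$ by $(X,\lambda)$. The result is an exact symplectic manifold which agrees with the symplectization of $Z_\pm$ for $\pm t\gg0$, and truncating its ends gives an exact cobordism.

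By Alexander duality, the inclusions of $M(\Lambda_\pm)$ into $X$ induce isomorphisms on homology. The Mayer--Vietoris sequence then shows that we have a homology cobordism.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}
\label{thm:main}
Let $Z$ be a closed connected contact $3$-manifold. Then $Z$ contains two disjoint copies of $M(U)$ such that replacing both by $M(\Lambda)$ gives a tight contact manifold $Y$. There are exact homology cobordisms from $Y$ to $Z$ and from $Z$ to $Y$.
\end{theorem}

\begin{proof}
Choose $N$ small enough that Proposition~\ref{prop:replace} applies to both $\Lambda\prec U$ and $U\prec\Lambda$. The last assertion is then automatic, and it remains to choose the copies of $M(U)$ so that $Y$ is tight. Note that $M(U)$ is a standard solid torus, while $M(\Lambda)$ is a maximal exterior by Theorem~\ref{thm:knot}.

First let $Z_0$ be $S^3$ with the contact structure supported by the negative Hopf band, which is overtwisted; see \cite{etnyre-ob}. The union of two pages is a convex torus whose dividing set is the binding. It splits $Z_0$ into two standard solid tori $H_1$ and $H_2$, with Legendrian cores $c_1$ and $c_2$. By (C2), we can embed $M(U)$ in $\Int H_i$ as an arbitrarily thin standard neighborhood of $c_i$. By (C3), the complement of these two copies of $M(U)$ is an invariant layer $E$. Proposition~\ref{prop:gluing} now shows that
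\[
Y_0=M(\Lambda)\cup E\cup M(\Lambda)
\]
is tight, however thin the two neighborhoods were chosen.

Now let $Z$ be arbitrary. Since $Z_0$ is overtwisted, there is a Stein cobordism from $Z_0$ to $Z$ \cite{eh-cobordisms}. Thus $Z$ is obtained from $Z_0$ by taking connected sums with copies of the tight $S^1\times S^2$ and then performing Legendrian surgery on a link. By general position we may assume that these operations take place away from $c_1\cup c_2$, and we choose the copies of $M(U)$ thin enough to avoid them as well.

These copies of $M(U)$ then survive in $Z$. Replacing them by $M(\Lambda)$ gives a manifold $Y$ which is obtained from $Y_0$ by the same connected sums and Legendrian surgeries. Both operations preserve tightness of closed contact manifolds \cite{colin-sum,wand}, so $Y$ is tight.
\end{proof}

\begin{corollary}
\label{cor:minimal}
The tight contact manifold $Y_0$ is an irreducible integral homology sphere. It admits an exact cobordism to every closed connected contact $3$-manifold, but no Weinstein cobordism to an overtwisted one.
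\end{corollary}

\begin{proof}
The manifold $Y_0$ is homology cobordant to $S^3$, and it is irreducible because it is a union of two nontrivial knot exteriors along their boundaries. We obtain the exact cobordisms by composing the one from $Y_0$ to $Z_0$ with the Stein cobordisms of \cite{eh-cobordisms}. The last assertion follows from \cite{colin-sum,wand}.
\end{proof}

\begin{remark}
Contact homology vanishes for overtwisted manifolds \cite{yau}, and exact cobordisms induce unital maps on it \cite{pardon}, so it vanishes for $Y_0$. The cobordism maps of \cite{ht} show in the same way that the contact class of $Y_0$ in embedded contact homology is zero. Since $H_2(Y_0)=0$, twisted coefficients do not help in either theory.
\end{remark}

\begin{remark}
Our examples are not explicit, since we have no bound on the number of stabilizations in Theorem~\ref{thm:dr}. The cobordisms from $Y_0$ to $Z_0$ and back are not inverse to each other, so we do not decide whether the symplectization of a contact $3$-manifold determines if it is tight. Finally, $\Lambda$ bounds a Lagrangian disk, so it has no bearing on \cite[Conjecture~4.1]{cns}, which predicts that every slice knot with $\maxtb=-1$ bounds one.
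\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
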